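# List-Decodable Covariance Estimation with Nearly Optimal Error

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how well a Gaussian with unknown mean and covariance can be list-decoded in polynomial time. When an $\alpha$ fraction of the sample survives corruption, the algorithm of Ivkov and Kothari returns $2^{\mathrm{poly}(1/\alpha)}$ Gaussians, one of them within total variation distance $1-2^{-\mathrm{poly}(1/\alpha)}$ of the truth. In the same strong contamination model, we reach distance $1-\Omega(\alpha/\log^2(1/\alpha))$ with a list of size $2^{\mathrm{polylog}(1/\alpha)}$, using $d^{\tilde O(1/\alpha^2)}$ samples and time. No list of dimension-independent size can beat $1-O(\alpha\sqrt{\log(1/\alpha)})$. If the adversary only adds points, we reach distance $1-\tilde\Omega(\alpha)$ with $1.01/\alpha$ candidates. We prove that this is impossible under strong contamination, where $1.01/\alpha$ candidates still give $1-\tilde\Omega(\alpha^2)$.

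## 1 Introduction

How much can an efficient algorithm learn about a high-dimensional Gaussian when an adversary supplies most of the input?

With a small fraction of outliers, polynomial-time estimators are optimal in total variation distance up to logarithmic factors [DKKLMS16]. If the inliers form only an $\alpha\le 1/2$ fraction, the Gaussian is not identifiable, and one asks for a short list containing a good candidate [BBV08, CSV17]. Total variation distances are then close to $1$, so the quantity of interest is the *overlap*
$$\omega(G,H)=1-d_{\mathsf{TV}}(G,H)=\int\min(G,H).$$

**List-decodable covariance estimation.** Ivkov and Kothari [IK22] gave the first polynomial-time algorithm whose overlap and list size are independent of the dimension. Their overlap is $2^{-\mathrm{poly}(1/\alpha)}$, while the statistical barrier they point out is at overlap about $\alpha$. We know of no published improvement.

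**This work.** We close this exponential gap up to logarithmic factors, with a smaller list and a smaller running time. We also show that nearly optimal overlap is compatible with a list of size $O(1/\alpha)$ when the adversary only adds points, but not under strong contamination.

### 1.1 Our Results

The following definition covers both standard adversaries.

**Definition 1.1 (Corruption model).** Let $0<\alpha\le 1/2$ and $\alpha\le\gamma\le1$. Draw an i.i.d. sample $X$ of size $\gamma n$ from $G$. An adversary inspects $X$, keeps $\alpha n$ of its points (the *inliers*), and adds $(1-\alpha)n$ arbitrary points. The resulting multiset $Y$ is an *$(\alpha,\gamma)$-corrupted sample*. The case $\gamma=1$ is the *strong contamination model* of [IK22]. The case $\gamma=\alpha$ is the *additive model*.

**Main result.** Below, $G$ is any Gaussian on $\mathbb R^d$ with $d\ge2$. Its covariance may be singular.

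**Theorem 1.2 (Nearly optimal error).** There is an algorithm that, given an $(\alpha,\gamma)$-corrupted sample from $G$ of size $n\ge d^{\tilde O(1/\alpha^2)}$, runs in time $n^{O(1)}$ and returns $2^{\mathrm{polylog}(1/\alpha)}$ Gaussians. With probability $0.99$, one of them, $H$, satisfies
$$d_{\mathsf{TV}}(G,H)\le 1-\Omega\big(\alpha/\log^2(1/\alpha)\big).$$
In the additive model, $H$ satisfies $\mathrm{KL}(G\|H)\le\ln(1/\alpha)+O(1)$, and hence $d_{\mathsf{TV}}(G,H)\le1-\Omega(\alpha)$.

Any list must have $\lfloor1/\alpha\rfloor$ members, because $Y$ may consist of that many distant Gaussian samples. The next theorem matches this, including the leading constant.

**Theorem 1.3 (Optimal list size).** Let $0<\eta\le1/2$ and $\beta=\eta^2\alpha^2/\gamma$. There is an algorithm that, given an $(\alpha,\gamma)$-corrupted sample from $G$ of size $n\ge d^{\tilde O(1/\beta^2)}$, runs in time $n^{O(1)}2^{\mathrm{poly}(\gamma/\alpha)}$ and returns at most $\frac1{(1-\eta)\alpha}$ Gaussians. With probability $0.99$, one of them has overlap $\Omega(\beta/\log^2(1/\beta))$ with $G$.

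| | Model | Overlap | List size | Samples |
|---|---|---|---|---|
| [IK22] | strong | $2^{-\mathrm{poly}(1/\alpha)}$ | $2^{\mathrm{poly}(1/\alpha)}$ | $d^{\mathrm{poly}(1/\alpha)}$ |
| Theorem 1.2 | strong | $\tilde\Omega(\alpha)$ | $2^{\mathrm{polylog}(1/\alpha)}$ | $d^{\tilde O(1/\alpha^2)}$ |
| Theorem 1.3 | strong | $\tilde\Omega(\alpha^2)$ | $1.01/\alpha$ | $d^{\tilde O(1/\alpha^4)}$ |
| Theorem 1.3 | additive | $\tilde\Omega(\alpha)$ | $1.01/\alpha$ | $d^{\tilde O(1/\alpha^2)}$ |

**Lower bounds.** Overlap $\tilde\Theta(\alpha)$ is optimal, and the last row cannot be extended to strong contamination.

**Theorem 1.4.** There are constants $c,C>0$ such that the following hold for all sufficiently small $\alpha$ and all $n\ge20/\alpha$, regardless of running time.

1. For every $N$, if $d$ is large enough, no algorithm returning $N$ Gaussians guarantees overlap $C\alpha\sqrt{\log(1/\alpha)}$ with probability $1/2$. This holds already in the additive model.
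2. For some $d=\mathrm{poly}(1/\alpha)$, no algorithm returning $\alpha^{-1-c}$ Gaussians guarantees overlap $\alpha^{1+c}$ with probability $1/2$ under strong contamination.

**Running time.** There is evidence that the exponent $1/\alpha^2$ is also correct. Gauss–Hermite quadrature gives a law on $\mathbb R$ that has an atom of mass at least $\alpha$ at $0$ and matches $\Omega(1/\alpha^2)$ Gaussian moments. Such laws, placed along a hidden direction, are hard for statistical query algorithms [DKS17, DKRS23]. We do not use this below.

**Limitations.** We treat Gaussian inliers and count real arithmetic operations, whereas [IK22] also covers other certifiably anti-concentrated and hypercontractive distributions and tracks bit complexity. Under strong contamination, the smallest list that achieves overlap $\tilde\Omega(\alpha)$ remains open between $\alpha^{-1-c}$ and $2^{\mathrm{polylog}(1/\alpha)}$.

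### 1.2 Comparison with Related Work

**List-decoding Gaussians.** Diakonikolas, Kane, Lee, Pensia and Pittas [DKLPP23] obtain $O(1/\alpha)$ candidates in time $\mathrm{poly}(d/\alpha)$. Their guarantee is in relative Frobenius norm and implies no bound on the overlap. For known covariance, Chen, Compton, Kane and Li [CCKL25] show that larger dimension-independent lists give arbitrarily high accuracy. Theorem 1.4(1) rules out an analogue for unknown covariance.

**Bosonic Gaussian states.** Arulandu, Chen, Chen, Li and Ma [ACCLM26] use [IK22] as a warm start for agnostic tomography and then truncate to low photon number. Their refinement needs quantum measurements. Our Lemma 5.3 is a classical counterpart of their truncation.

**Borrowed ideas.** Several ingredients have known antecedents.

- Section 7.2 follows the plan of [IK22] of alternating coarse estimation with cuts along thin slabs.
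- Discriminators were used for robust estimation in [GLYZ19], and Lemma 5.1 is a form of the dense model theorem [RTTV08].
- Lemma 4.1 adapts the minimum covariance determinant principle [Rou85].
- Lemma 3.3 is in the spirit of reductions from adaptive to oblivious adversaries [BLMT22].
- Decreasing noise levels come from [SE19], and removing one cluster at a time appears in [CMY20].

## 2 Technical Overview

**Key bottleneck: parameter distance is too coarse.** The overlap of two Gaussians can be exponentially small in their parameter distance. Even a KL bound of $O(\log(1/\alpha))$ yields only overlap $\alpha^{O(1)}$. We need divergences of $\ln(1/\alpha)+O(1)$, with leading constant one.

**Gaussian surrogates (Section 4).** Under strong contamination we do not aim at $G$ itself. We aim at the Gaussian $S$ that has the mean and covariance of a trimmed part of the inliers. It is within divergence $\ln(2/\alpha)$ of $G$, so it suffices to find $H$ with $\mathrm{KL}(S\|H)\le\ln(1/\alpha)+O(1)$.

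**Discriminators (Section 5).** Since $\ln(S/H)$ is quadratic, its average over the trimmed inliers is exactly $\mathrm{KL}(S\|H)$. If this exceeds $\ln(C/\alpha)$, Jensen's inequality shows that $S/H$ has average $\Omega(C)$ on the whole data set, while its average under $H$ is $1$. We train a logistic classifier with polynomial features to tell the data from $H$. By approximating $\sqrt{S/H}$ with a polynomial, we show that the classifier also tells a smoothed copy of $S$ from $H$.

**Local search (Section 6).** We smooth the classifier and compute its gradient and Hessian at a random point. With dimension-independent probability, they give a move that brings $H$ closer to $S$.

**Combining the subroutines (Sections 7 and 8).** Local search needs a warm start. We get one by adding Gaussian noise to the data and halving it $O(\log(1/\alpha))$ times. This either finds $H$ or exposes a very thin direction of $G$, along which we cut the data. For short lists, we accept a candidate only if it accounts for almost an $\alpha$ fraction of the data, and then we remove that fraction.

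## 3 Preliminaries

The letters $c,C$ denote positive absolute constants that may change from line to line. We write $P$ for the uniform distribution on $Y$ and $D(\cdot\|\cdot)$ for KL divergence. For a measure $\nu$, we write $\nu(f)=\int f\,d\nu$, $|\nu|=\nu(1)$ and $\|f\|_\nu=\nu(f^2)^{1/2}$. The Gaussian with the mean and covariance of $\nu/|\nu|$ is $\mathcal N[\nu]$. A *quadratic* is a polynomial of degree at most two.

The *coordinates of* a Gaussian $H$ are affine coordinates on its support in which $H=\mathcal N(0,I)$. In these coordinates, $\nu_\rho$ is the image of $\nu$ under $x\mapsto\rho x+\sqrt{1-\rho^2}\,z$ with independent $z\sim\mathcal N(0,I)$. The Ornstein–Uhlenbeck operator $U_\rho$ satisfies $\nu_\rho(f)=\nu(U_\rho f)$ and is self-adjoint on $L^2(H)$. Two Gaussians at finite divergence have the same support.

### 3.1 Computational Model

We use a real RAM with elementary functions, Gaussian sampling and exact eigendecomposition. Some integrals are estimated by median-of-means sampling. The failure probability of these estimates can be made negligible at logarithmic cost, and we suppress it.

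### 3.2 Analytic Properties of Gaussians

**Fact 3.1.** Let $H=\mathcal N(0,I)$ and $S=\mathcal N(\mu,\Sigma)$, where $\Sigma$ has eigenvalues $s_i$. Put $R(S|H)=1+|\mu|^2+\|\Sigma-I\|_F$ and $\kappa(s)=\frac12(s-1-\ln s)$. Let $B\ge1$.

**(a)** $D(S\|H)=\frac12|\mu|^2+\sum_i\kappa(s_i)$. Thus $D(S\|H)\le B$ implies $R(S|H)\le CB$ and $\Sigma\succeq e^{-2B-1}I$. Conversely, $\Sigma\succeq e^{-B}I$ implies $D(S\|H)\le|\mu|^2+CB\|\Sigma-I\|_F^2$.

**(b)** If $\Sigma\succ0$, then under $S$ the quadratic $\ln(S/H)$ has variance $\frac12\|\Sigma-I\|_F^2+\mu^\top\Sigma\mu\le R(S|H)^2$.

**(c)** (Hypercontractivity.) For polynomials $p$ and $t\ge2$, $\|p\|_{L^t(S)}\le(t-1)^{\deg p/2}\|p\|_S$. Hence a quadratic $q$ satisfies $S(|q|>et\|q\|_S)\le e^{-t}$. If $Q\le e^LS$ is a probability measure and $L\ge2$, then $\|q\|_{L^4(Q)}\le\|q\|_{L^{2L}(Q)}\le4L\|q\|_S$.

We use one earlier robust estimator, in a weak form.

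**Fact 3.2 ([CSV17, DKKLT21]).** Suppose that among $n$ given points there are $\alpha n$ over which the average of $(z-\mu)(z-\mu)^\top$ is at most $\sigma^2I$. Given $\alpha$ and $\sigma$, one can compute in polynomial time $\mathrm{poly}(1/\alpha)$ vectors such that, with probability at least $1/2$, one of them is within $\sigma\cdot\mathrm{poly}(1/\alpha)$ of $\mu$.

### 3.3 Good Samples

Fix an integer $k\ge100/\alpha^2$, to be chosen later, and put $\epsilon=e^{-2k}$. A *basic set* is a set $\{p>0\}$ with $\deg p\le2k$. Let $\mathcal A$ consist of all Boolean combinations of $k$ basic sets. By the Sauer–Shelah lemma, its VC dimension is $d^{O(k)}$.

A *test* is an average of indicators of sets in $\mathcal A$. Suppose $f_1,\dots,f_j$ take values in $[0,1]$, $j\le k/3$, and each superlevel set of each $f_i$ is a Boolean combination of three basic sets. Then $\prod_if_i=\int_{[0,1]^j}\prod_i\mathbf 1[f_i>t_i]\,dt$ is a test.

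Write $\nu\lhd P$ if $\nu(f)\le P(f)+\epsilon$ for every test $f$. This relation is preserved if we decrease $\nu$. It is also preserved if we apply the same affine map, or add the same independent noise, on both sides.

**Lemma 3.3 (Good samples).** Let $n\ge(dk)^{Ck}$ and let $\hat G$ be uniform on $X$. With probability $0.999$, whatever the adversary does:

- **(G1)** $\hat G(q^2)\le2G(q^2)$ for every quadratic $q$.
- **(G2)** $\hat G(A)\le G(A)+\epsilon$ for every $A\in\mathcal A$.
- **(G3)** There is a measure $\nu_*\le\gamma G$ with $|\nu_*|=\alpha$ and $\nu_*\lhd P$.

*Proof.* Take an orthonormal basis of the quadratics in $L^2(G)$. By Fact 3.1(c), its empirical Gram matrix has expected squared Frobenius distance $O(d^4/|X|)$ from $I$. This gives (G1). The VC theorem gives (G2).

For (G3), the measures $\nu\le\gamma G$ of mass $\alpha$ form a convex set whose densities are weakly compact in $L^2(G)$. By the minimax theorem, it suffices to show that $\min_\nu\nu(f)\le P(f)+\epsilon$ for each finite convex combination $f$ of indicators from $\mathcal A$. The minimizing $\nu$ fills a sublevel set of $f$, so for some $t\in[0,1]$,
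$$\min_\nu\nu(f)=\alpha t-\gamma G((t-f)_+).$$
Summing $f\ge t-(t-f)_+$ over the inliers gives $P(f)\ge\alpha t-\gamma\hat G((t-f)_+)$. It remains to bound $\sup_{f,t}(\hat G-G)((t-f)_+)$. Rademacher averages do not increase under convex hulls. Symmetrization and contraction therefore bound the expected supremum by $(d^{O(k)}/|X|)^{1/2}\le10^{-4}\epsilon$, and Markov's inequality finishes the proof. ∎

Until Section 9 we assume that $n\ge(dk)^{Ck}$ and that (G1)–(G3) hold.

## 4 Gaussian Surrogates

This section defines the Gaussian that our algorithm searches for, and shows that finding it is enough.

**Lemma 4.1 (Surrogate).** Let $\nu_0\le\gamma G$ have mass $m>0$. There is $\nu\le\nu_0$ with $|\nu|\ge m/2$ such that $S=\mathcal N[\nu]$ satisfies
$$D(S\|G)\le\ln(2\gamma/m)\qquad\text{and}\qquad\nu/|\nu|\le(2\gamma/m)^3S.$$
If $m=\gamma$, we may take $\nu=\nu_0$ and $S=G$.

*Proof.* The last claim is immediate. Work in the coordinates of $G$. For nonzero $\nu\le\nu_0$, put $Q=\nu/|\nu|$ and $S=\mathcal N[\nu]$. Since $\ln(S/G)$ is quadratic, Jensen's inequality gives
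$$D(S\|G)=Q(\ln(S/G))\le\ln Q(S/G)\le\ln(\gamma/|\nu|).\tag{4.1}$$
Let $M=2\ln(2\gamma/m)>1$ and
$$\Phi(\nu)=|\nu|\big(D(\mathcal N[\nu]\|G)+M\big)=\max_{S'\text{ Gaussian}}\nu\big(\ln(S'/G)+M\big).$$
The two expressions agree because moment matching maximizes Gaussian likelihood.

We have $\Phi(\nu_0)\ge mM$. The function $x(\ln(\gamma/x)+M)$ increases on $(0,\gamma]$, so (4.1) gives $\Phi(\nu)\le\frac34mM$ when $|\nu|\le m/2$. On the weakly compact set where $|\nu|\ge m/2$, $\Phi$ is continuous. Hence $\Phi$ has a maximizer $\nu$, and $|\nu|\ge m/2$.

Let $S=\mathcal N[\nu]$. Then $\nu$ gives no mass to $\{\ln(S/G)+M<0\}$, since deleting that mass would increase $\Phi$. So $\nu\le\gamma e^MS$, which is the second bound. The first is (4.1). ∎

**Lemma 4.2 (From divergence to overlap).** If Gaussians $S,G,H$ satisfy $D(S\|G)\le B$ and $D(S\|H)\le B$ with $B\ge1$, then $\omega(G,H)\ge ce^{-B}/B^2$.

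*Proof.* Assume $G\ne H$. Put $\ell=\ln(G/H)$ and $Z_t=\int G^tH^{1-t}$. By Jensen's inequality under $S$, for $t\in[0,1]$,
$$\ln Z_t\ge-tD(S\|G)-(1-t)D(S\|H)\ge-B.$$
The strictly convex function $\ln Z_t$ vanishes at $0$ and $1$, so it has an interior minimizer $t$. There the Gaussian $J=G^tH^{1-t}/Z_t$ satisfies $J(\ell)=0$, and thus $D(J\|G)=D(J\|H)=-\ln Z_t\le B$. Since $\ell=\ln(J/H)-\ln(J/G)$, Fact 3.1(a,b) gives $\|\ell\|_J\le CB$. With $\zeta=J(|\ell|\le1)$,
$$\omega(G,H)=Z_t\,J\big(\min(e^{(1-t)\ell},e^{-t\ell})\big)\ge e^{-B-1}\zeta.$$

By hypercontractivity, $J(\ell_+)=J(\ell_-)\ge c\|\ell\|_J$. So $\ell$ takes each sign with probability at least some constant $c_0$. If $\zeta\ge c_0/2$ we are done. Otherwise let $f$ be $\ell$ clipped to $[-1,1]$. It takes each of the values $\pm1$ with probability at least $c_0/2$. The Gaussian $L^1$ Poincaré inequality, in the coordinates of $J$, gives
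$$c_0\le J(|f-J(f)|)\le C\,J(|\nabla f|)\le C\sqrt\zeta\,\|\nabla\ell\|_J\le C\sqrt\zeta\,B.$$
Hence $\zeta\ge c/B^2$. ∎

## 5 Polynomial Discriminators

This section constructs a classifier that compares the data with a hypothesis $H$, and proves the inequality that we use to analyze it.

**Lemma 5.1 (Training).** Let $P'$ be a measure of known mass at most $1$ that we can sample, let $H$ be a Gaussian, and let $0<\lambda\le e^k$. With $(dk)^{O(k)}$ draws and operations we can compute $\phi:\mathbb R^d\to[0,1]$ such that
$$\big|P'((1-\phi)r^2)-\lambda H(\phi r^2)\big|\le e^{-k}H(r^2)\quad\text{whenever }\deg r\le k.\tag{5.1}$$
Moreover, $\phi=1$ off the support of $H$, and the superlevel sets of $\phi$ and $1-\phi$ are Boolean combinations of three basic sets.

We call $\phi$ the *discriminator* for $(P',H,\lambda)$.

*Proof.* In the coordinates of $H$, let $h$ be the vector of orthonormal Hermite polynomials of degree at most $2k$. Let $\mathcal B$ be the ball $|x|^2\le Cdk$ in the support of $H$. Then $H(\mathcal B^c)\le e^{-10k}$, and $|h|\le(dk)^{O(k)}$ on $\mathcal B$. Consider the logistic loss
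$$\mathcal L(u)=P'\big(\mathbf 1_{\mathcal B}\ln(1+e^{-\langle u,h\rangle})\big)+\lambda H\big(\ln(1+e^{\langle u,h\rangle})\big).$$
It is nonnegative, $\mathcal L(0)\le1+\lambda$, and its Hessian has norm $(dk)^{O(k)}$. With $\sigma=1/(1+e^{-\langle u,h\rangle})$, its gradient is $\lambda H(\sigma h)-P'(\mathbf 1_{\mathcal B}(1-\sigma)h)$, which we can estimate to accuracy $e^{-5k}$ by sampling. So gradient descent finds $u$ with $|\nabla\mathcal L(u)|\le e^{-4k}$ in $(dk)^{O(k)}$ steps.

Set $\phi=\sigma$ on $\mathcal B$ and $\phi=1$ elsewhere. The left side of (5.1) is at most $(e^{-4k}+\lambda H(\mathcal B^c)^{1/2})\|r^2\|_H$. Finally, $\|r^2\|_H\le3^kH(r^2)$ by Fact 3.1(c). ∎

If $Q\le fH$ held pointwise and $S=\mathcal N[Q]$, the argument for (4.1) would give $S(f)\ge e^{D(S\|H)}$. The next theorem recovers nearly this from low-degree information.

**Theorem 5.2.** Let $L$ exceed a sufficiently large constant, $1\le T\le e^L$, and $k\ge T^2L^{13}$. Let $H=\mathcal N(0,I)$. Let $Q$ be a probability measure with $Q\le e^LS$, where $S=\mathcal N[Q]$. Suppose that $Q_0\le Q$ has mass at least $1-e^{-L/4}$, that $0\le f\le e^L$, and that
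$$Q_0\big(\min(r^2,e^k)\big)\le H(fr^2)+1\quad\text{whenever }\deg r\le k.\tag{5.2}$$
Then for some $\rho\in[0,1]$,
$$S_\rho(f)\ge\tfrac1{80}\min\big(e^{D(S\|H)},T\big)-1.$$

The proof uses the following approximation.

**Lemma 5.3.** Let $H=\mathcal N(0,I)$. Let $S$ be a Gaussian with $R(S|H)\le R$ and covariance eigenvalues in $[\tau,1/\tau]$. Let $r$ be the projection of $\psi=\sqrt{S/H}$ onto polynomials of degree at most $k$ in $L^2(H)$. Then $\|\psi-r\|_H^2\le e^{2R^2}(1+\tau/2)^{-k}$.

*Proof.* Rotate so that $S=\bigotimes_i\mathcal N(\mu_i,s_i)$. Then $\psi H$ is proportional to $\bigotimes_i\mathcal N(m_i,1+\theta_i)$, where $\theta_i=\frac{s_i-1}{s_i+1}$ and $m_i=\frac{\mu_i}{1+s_i}$. Let $\psi_j$ be the degree-$j$ Hermite component of $\psi$. The identity
$$\int\mathcal N(m,1+\theta)^2/\mathcal N(0,1)=(1-\theta^2)^{-1/2}e^{m^2/(1-\theta)}$$
gives, for $0\le z\le1$,
$$\Psi(z):=\sum_jz^j\|\psi_j\|_H^2=\|U_{\sqrt z}\psi\|_H^2\ \propto\ \prod_i(1-z^2\theta_i^2)^{-1/2}\exp\Big(\frac{zm_i^2}{1-z\theta_i}\Big).$$
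The right side is analytic for $|z|<1/\max_i|\theta_i|$, so the series converges to it there.

We have $1-|\theta_i|\ge\tau$. For $1\le z\le1+\tau/2$, this gives $1-z^2\theta_i^2\ge\tau/2$ and $1-z\theta_i\ge(1-\theta_i)/2=1/(1+s_i)$. Hence
$$(\ln\Psi)'(z)=\sum_i\Big(\frac{z\theta_i^2}{1-z^2\theta_i^2}+\frac{m_i^2}{(1-z\theta_i)^2}\Big)\le\frac3\tau\sum_i(s_i-1)^2+|\mu|^2.$$
Since $\Psi(1)=1$, we get $\Psi(1+\tau/2)\le e^{2R^2}$. This bounds $\sum_{j>k}\|\psi_j\|_H^2$ as claimed. ∎

*Proof of Theorem 5.2.* Write $S=\mathcal N(\mu,\Sigma)$ and $R=R(S|H)$.

**Step 1: $R\le CL^3$.** Let $q$ be a quadratic with $\|q\|_H=1$. Put $j=\lceil L\rceil$ and $r=e^{L/2}(q/(20j))^j$. By Fact 3.1(c), $H(r^2)\le e^L10^{-2j}\le e^{-L}$. So (5.2) gives $e^LQ_0(|q|>20j)\le2$, and therefore
$$Q(|q|>20j)\le2e^{-L/4}.\tag{5.3}$$

First take $q=\langle v,x\rangle$ with $|v|=1$. By (5.3), Cauchy–Schwarz and Fact 3.1(c),
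$$\|q\|_S^2=Q(q^2)\le(20j)^2+CL^2e^{-L/8}\|q\|_S^2.$$
Thus $\Sigma+\mu\mu^\top\preceq CL^2I$.

Next take $q=(x^\top Ax-\mathrm{tr}A)/\sqrt2$, with $A$ symmetric and $\|A\|_F=1$. Its variance under $S$ is now at most $CL^4$, so $\|q-S(q)\|_{L^4(Q)}\le CL^3$. With (5.3), this forces $|S(q)|\le CL^3$. Hence $\|\Sigma+\mu\mu^\top-I\|_F\le CL^3$, and the claim follows.

**Step 2: Smoothing.** Put $s_0=1/(2eT^2)$, $\tau=s_0/R^2$ and $\rho=\sqrt{1-\tau}$. Let $S'=S_\rho$ and $D'=D(S'\|H)$. The covariance of $S'$ has eigenvalues $s_i+\tau(1-s_i)\in[\tau,1/\tau]$, and $R(S'|H)\le R$. By Fact 3.1(a), $D'\le CL^7$.

If some $s_i<s_0$, then $D'\ge\kappa(2s_0)\ge\ln T$. Otherwise convexity of $\kappa$ gives
$$D(S\|H)-D'\le\frac\tau2\Big(|\mu|^2+\sum_i\frac{(s_i-1)^2}{s_i}\Big)\le\frac12.$$
In both cases,
$$e^{D'}\ge e^{-1/2}\min\big(e^{D(S\|H)},T\big).\tag{5.4}$$

**Step 3: An upper bound.** Let $\psi=\sqrt{S'/H}$ and take $r$ from Lemma 5.3. Since $k\tau\ge cL^7$ and $R^2\le CL^6$, we have $\|\psi-r\|_H^2\le e^{-2L}$. Apply (5.2) to $x\mapsto r(\rho x+\sqrt\tau z)$ and average over $z\sim\mathcal N(0,I)$. Using $r^2\le2\psi^2+2(r-\psi)^2$ and $H(\psi^2U_\rho f)=S_{\rho^2}(f)$, we obtain
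$$(Q_0)_\rho\big(\min(r^2,e^k)\big)\le H(r^2U_\rho f)+1\le2S_{\rho^2}(f)+2.\tag{5.5}$$

**Step 4: A lower bound.** Let $\ell=\ln(S'/H)$. We have $Q_\rho\le e^LS'$ and $\mathcal N[Q_\rho]=S'$. Therefore $Q_\rho(\ell)=D'$, and $\|\ell-D'\|_{Q_\rho}\le4LR$ by Fact 3.1(b,c).

Let $E=\{|r-\psi|\le\psi/2,\ \ell\le k\}$. Under $S'$, the first condition fails with probability at most $4e^{-2L}$, by Markov's inequality. The second fails with probability at most $e^{-2L}$, by Fact 3.1(c). So the restriction $Q_1$ of $(Q_0)_\rho$ to $E$ satisfies $Q_1\le Q_\rho$ and $|Q_1|\ge1-2e^{-L/4}$. By Cauchy–Schwarz,
$$|Q_1(\ell-D')|=|(Q_\rho-Q_1)(\ell-D')|\le CLRe^{-L/8}\le1/2.$$
Jensen's inequality now gives $Q_1(e^\ell)\ge\frac12e^{D'-1}$. On $E$ we have $\min(r^2,e^k)\ge e^\ell/4$, so the left side of (5.5) is at least $e^{D'-1}/8$. Combining this with (5.4) and $16e^{3/2}<80$ proves the theorem, with $\rho^2$ in place of $\rho$. ∎

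## 6 Local Search

This section turns a discriminator into a better hypothesis. The success probability does not depend on the dimension.

> **Algorithm 6.1 (One step).**
>
> **Given:** a Gaussian $H$, a function $\phi$ with values in $[0,1]$, and $B\ge2$.
>
> **Operation** (in the coordinates of $H$):
> 1. Draw $s$ uniformly from $\{2^{-1},\dots,2^{-\lceil CB\rceil}\}$, and draw $x\sim\mathcal N(0,(1-s)I)$.
> 2. With $z\sim\mathcal N(0,I)$, estimate $u_1(x)=\mathbb E[\phi(x+\sqrt sz)z]$ and $u_2(x)=\mathbb E[\phi(x+\sqrt sz)(zz^\top-I)]$ to accuracy $e^{-CB}$. Normalize the estimates to get $v$ and $A$ with $|v|=\|A\|_F=1$.
> 3. Draw $z'\sim\mathcal N(0,I)$, and draw $t=\pm cB^{-3}$ with a random sign.
>
> **Output:** one of $\mathcal N(tv,I)$, $\mathcal N(tAz'/|Az'|,I)$ and $\mathcal N(0,(I-tA)^{-1})$, chosen uniformly.

This uses $\mathrm{poly}(d)e^{O(B)}$ evaluations of $\phi$.

**Lemma 6.2 (Progress).** Let $S$ be a Gaussian with $D(S\|H)\le B$, and let $a\ge e^{-B}$. Suppose that $H(\phi)\le a$, and that $S_\rho(\phi)\ge4a$ for some $\rho\in[0,1]$. With probability at least $e^{-CB^2}$, the output $H'$ of Algorithm 6.1 satisfies $D(S\|H')\le D(S\|H)-cB^{-6}$.

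*Proof.* Write $S=\mathcal N(\mu,I+\Delta)$ and $F(\rho)=S_\rho(\phi)$. By Fact 3.1(a), $|\mu|^2+\|\Delta\|_F\le CB$.

**Choosing the scale.** Fact 3.1(a) and Pinsker's inequality give $d_{\mathsf{TV}}(S_\rho,S)\le a$ when $\rho\ge1-e^{-CB}$. So $F$ first reaches $2a$ at some $\rho_*\le1-e^{-CB}$. We have $\int_0^{\rho_*}F'\ge a$ and $\int_0^{\rho_*}\frac{d\rho}{1-\rho^2}\le CB$. Hence some $\rho\le\rho_*$ satisfies
$$F(\rho)\le2a\qquad\text{and}\qquad(1-\rho^2)F'(\rho)\ge a/(CB).$$
With probability $\Omega(1/B)$, the algorithm draws $s$ with $(1-\rho^2)/4<s\le(1-\rho^2)/2$. Condition on this.

**Choosing the point.** Let $u=\phi*\mathcal N(0,sI)$, so that $\nabla u=u_1/\sqrt s$ and $\nabla^2u=u_2/s$. Put
$$S^-=\mathcal N(\rho\mu,(1-s)I+\rho^2\Delta),\qquad H^-=\mathcal N(0,(1-s)I).$$
Then $F(\rho)=S^-(u)$. Differentiating with $s$ fixed gives
$$F'(\rho)=S^-\big(\langle\mu,\nabla u\rangle+\rho\langle\Delta,\nabla^2u\rangle\big).$$
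So $Z=|\langle\mu,u_1\rangle|+|\langle\Delta,u_2\rangle|$ satisfies $S^-(Z)\ge sF'(\rho)\ge a/(C_1B)$ for a constant $C_1$. Also $S^-(u+a)\le3a$, and $Z\le CB$ everywhere. It follows that the event
$$E=\{Z\ge(u+a)/(6C_1B)\}$$
has $S^-(E)\ge a/(CB^2)\ge e^{-CB}$.

In the coordinates of $H^-$, the Gaussian $S^-$ is $S_{\rho/\sqrt{1-s}}$. By data processing, $D(S^-\|H^-)\le B$. By Fact 3.1, $\ln(S^-/H^-)\le CB^2$ outside a set of $S^-$-measure $S^-(E)/2$. Therefore $H^-(E)\ge e^{-CB^2}$. Condition on $x\in E$.

For a quadratic $q$ with $\|q\|_H=1$, splitting at $|q|=2eB$ and using Fact 3.1(c) gives
$$|\mathbb E[\phi(x+\sqrt sz)q(z)]|\le2eB\,u(x)+e^{-B}.$$
Thus $|u_1|,\|u_2\|_F\le CB(u+a)$. Since $x\in E$, after normalization we have $|\langle\mu,v\rangle|\ge\delta$ or $|\langle\Delta,A\rangle|\ge\delta$, where $\delta=c/B^2$.

**Choosing the move.** Each of the three moves changes the divergence from $S$ by at most $-tg+t^2$, where $g$ is respectively
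$$\langle\mu,v\rangle,\qquad\langle\mu,Az'\rangle/|Az'|,\qquad\tfrac12\langle\Delta+\mu\mu^\top,A\rangle.$$
If the first and third are both below $\delta/4$ in absolute value, then $|\mu^\top A\mu|\ge\delta/2$, so $|A\mu|\ge cB^{-5/2}$. In that case, with probability at least $1/3$ we have $|\langle\mu,Az'\rangle|\ge|A\mu|/2$ and $|Az'|\le2$.

In all cases, with constant probability the chosen move has $|g|\ge2|t|$ and $tg>0$. It then decreases the divergence by at least $t^2$. ∎

From now on put $b=\ln(1600/\alpha)$, fix a large constant $C_0$, and assume $k\ge e^{2b}(C_0b)^{13}$. Let $P'$ be a distribution. We say that a Gaussian $S$ is *planted in* $P'$ if $S=\mathcal N[\nu]$ for some $\nu\lhd P'$ with $|\nu|\ge\alpha/2$ and $\nu/|\nu|\le(2/\alpha)^3S$. This property is preserved by affine maps and by adding independent Gaussian noise.

**Theorem 6.3 (Local search).** Let $S$ be planted in a distribution $P'$ that we can sample. Suppose we are given $H$ and $B\ge C_0b$ with $D(S\|H)\le B$. With $(dk)^{O(k)}e^{O(B)}$ draws and operations, we can compute $H'$ such that $D(S\|H')\le b$ with probability at least $e^{-CB^9}$.

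*Proof.* Let $L=C_0b$, $\lambda=8e^{L/2}$ and $a=2/\lambda$. Repeat the following $CB^7$ times: compute the discriminator $\phi$ for $(P',H,\lambda)$, and update $H$ by Algorithm 6.1. Return a random iterate. It suffices to show that Lemma 6.2 applies whenever $b<D(S\|H)\le B$.

Taking $r=1$ in (5.1) gives $H(\phi)\le a$. Let $Q=\nu/|\nu|$, so that $Q\le e^{L/4}S$. If $Q(\phi)>e^{-L/4}$, then $S(\phi)\ge e^{-L/2}=4a$, as required.

Otherwise let $Q_0=(1-\phi)Q$. For $\deg r\le k$, the function $(1-\phi)\min(e^{-k}r^2,1)$ is a test. By $\nu\lhd P'$ and (5.1),
$$|\nu|\,Q_0\big(\min(r^2,e^k)\big)\le P'((1-\phi)r^2)+e^{-k}\le H\big((\lambda\phi+e^{-k})r^2\big)+e^{-k}.$$
So (5.2) holds with $f=2\lambda\phi/\alpha+1\le e^L$. Theorem 5.2 with $T=e^b$ gives $S_\rho(f)\ge20/\alpha-1$ for some $\rho$. Hence $S_\rho(\phi)\ge9/\lambda\ge4a$. ∎

## 7 List-Decodable Estimation with Nearly Optimal Error

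This section supplies the warm start and proves Theorem 1.2. Apply Lemma 4.1 to the measure $\nu_*$ from (G3). This gives a Gaussian $S$ planted in $P$ with $D(S\|G)\le\ln(2\gamma/\alpha)\le b$. We fix this $S$ throughout the section.

### 7.1 Removing Noise Gradually

**Lemma 7.1.** Suppose $A\succeq2sI$ with $s>0$, and $D(\mathcal N(\mu,A)\|\mathcal N(m,V))\le b$. Form $\bar V$ by raising each eigenvalue of $V$ that is below $2s$ to $2s$. Then
$$D\big(\mathcal N(\mu,A-sI)\,\|\,\mathcal N(m,\bar V-sI)\big)\le Cb^3.$$

*Proof.* In an eigenbasis of $V$ we have $A_{ii}\ge2s$, so $0\le\bar V_{ii}-V_{ii}\le|A_{ii}-V_{ii}|$. By Fact 3.1(a),
$$\|V^{-1/2}(\bar V-V)V^{-1/2}\|_F\le\|V^{-1/2}(A-V)V^{-1/2}\|_F\le Cb.$$
The new covariances differ by $A-\bar V$, and $\bar V-sI\succeq V/2$. So the new pair has $R\le Cb$. Also $A-sI\succeq A/2\succeq e^{-2b-2}V\succeq e^{-Cb}\bar V$. The converse part of Fact 3.1(a) finishes the proof. ∎

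Call a Gaussian $F$ a *frame* if $G(\ell^2)\le C\alpha^{-3}F(\ell^2)$ for every affine function $\ell$. Then $G$, $S$ and the inliers lie in the support of $F$. Given a frame, we project the data onto its support and use its coordinates. Let $\Sigma_S$ be the covariance of $S$ in these coordinates. Put $w=c_1\alpha^2$ and $s_*=c_1\alpha^6w^8$ for a small constant $c_1$.

**Lemma 7.2.** Given a frame, each of the following can be done in time $n^{O(1)}$ with success probability at least $\pi=e^{-\mathrm{poly}(b)}$.

1. Find $H$ with $D(S*\mathcal N(0,s_*I)\|H)\le b$.
2. If $\Sigma_S\succeq s_*I$, find $H$ with $D(S\|H)\le b$.
3. If $\Sigma_S\not\succeq s_*I$, find an affine $\ell$ with $\|\ell\|_G\le w^4$.

The third procedure always returns an affine function with unit gradient. We call its output a *probe*, and call the probe *good* if $\|\ell\|_G\le w^4$.

*Proof.* (1) Let $M=G(xx^\top)\preceq C\alpha^{-3}I$. If $\|A\|_F=1$, then $x^\top Ax$ has variance at most $C\alpha^{-6}$ under $G$. By (G1), Fact 3.2 applies to the points $yy^\top$, with center $M$ and $\sigma^2=C\alpha^{-7}$. Pick a random output and project it onto the positive semidefinite cone to get $\hat M$. With probability $\mathrm{poly}(\alpha)$, we have $\|\hat M-M\|_F\le\mathrm{poly}(1/\alpha)$.

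Since $D(S\|G)\le b$, Fact 3.1(a) then bounds both $\|\Sigma_S-\hat M\|_F$ and the norm of the mean of $S$ by $\mathrm{poly}(1/\alpha)$. So for $s=2^js_*$ with a suitable $j=O(b)$,
$$D\big(S*\mathcal N(0,sI)\,\|\,\mathcal N(0,\hat M+sI)\big)\le b.$$
Now halve $s$ repeatedly. After each halving, Lemma 7.1 gives a hypothesis within divergence $Cb^3$ of the new target $S*\mathcal N(0,sI)$. Theorem 6.3, applied to $P*\mathcal N(0,sI)$, brings the divergence back to $b$ with probability $e^{-\mathrm{poly}(b)}$. After $j$ halvings we reach $s_*$.

(2) Here $\Sigma_S+s_*I\succeq2s_*I$. One more application of Lemma 7.1 and Theorem 6.3 removes the remaining noise.

(3) Take $H=\mathcal N(m,V)$ from (1). Let $v$ be a unit eigenvector for the least eigenvalue of $V$, and set $\ell(x)=\langle v,x-m\rangle$. Fact 3.1(a), used twice with (1) and once with $D(S\|G)\le b$, gives
$$H(\ell^2)\le C\alpha^{-2}s_*,\qquad S(\ell^2)\le Cb\,H(\ell^2),\qquad G(\ell^2)\le Cb\,\alpha^{-2}S(\ell^2).$$
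Hence $G(\ell^2)\le w^8$. ∎

### 7.2 Cutting Along Thin Directions

It remains to find a frame in which $\Sigma_S\succeq s_*I$. The next algorithm maintains weights $W\le P$. They serve only to define the frame: the procedures of Lemma 7.2 always use the full data set.

> **Algorithm 7.3 (One run).**
>
> **Given:** $Y$ and $\alpha$.
>
> **Operation:** Start with $W=P$ and repeat the following.
> 1. Let $F=\mathcal N[W]$. If $F$ is a point mass, output it. Otherwise draw $\lceil C\pi^{-1}\ln n\rceil$ independent probes, using $F$ as the frame.
> 2. **Filter.** If some probe has $W(|\ell|>w)\le\alpha/4$, multiply $W$ by $1-\ell^2/\max_{\mathrm{supp}\,W}\ell^2$ and return to Step 1.
> 3. Otherwise let $\ell_0$ be the first probe, if any, with $W(|\ell_0|\le w^3)\ge|W|/2$. Take one random action:
>    - **Trim** (probability $1-\alpha$): restrict $W$ to $\{|\ell_0|\le w\}$.
>    - **Delete** (probability $\alpha/3$): restrict $W$ to $\{|\ell_0|>w^3\}$.
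>    - **Cut** (probability $\alpha/3$): restrict $W$ to $\{|\ell|\le w^3\}$ for a random probe $\ell$.
>    - **Stop** (probability $\alpha/3$): output the result of Lemma 7.2(2).
>
> Abort if the chosen action is undefined, if $|W|<\alpha/2$, or after $2n$ iterations.

**Theorem 7.4.** With probability at least $e^{-\mathrm{poly}(b)}$, Algorithm 7.3 outputs $H$ with $D(S\|H)\le b$.

*Proof.* Consider a *guided* process in which Step 3 follows the first applicable rule below.

- If $\Sigma_S\succeq s_*I$, Stop.
- If $\ell_0$ does not exist, Cut with a random good probe, and fail if there is none.
- If $\|\ell_0\|_G\ge w^2$, Delete.
- Otherwise, Trim.

Let $W_{\rm in}\le\hat G$ be the part of $W$ on the inliers. We claim that the guided process maintains $|W_{\rm in}|\ge3\alpha/4$. For affine $\ell$, (G1) gives $W_{\rm in}(\ell^2)\le2\|\ell\|_G^2$. If $\|\ell\|_G>0$, then (G2) and Gaussian anti-concentration give
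$$W_{\rm in}(|\ell|\le t\|\ell\|_G)\le Ct+\epsilon\qquad\text{for all }t>0.\tag{7.1}$$

Suppose the claim has held so far. Taking $t=c\alpha$ in (7.1) gives $F(\ell^2)\ge W(\ell^2)\ge c\alpha^3G(\ell^2)$. So $F$ is a frame. In particular, if $F$ is a point mass, then $F=G=S$.

In a Filter step, $W_{\rm in}(|\ell|\le w)\ge\alpha/2$, so (7.1) gives $\|\ell\|_G\le Cw/\alpha$. Also $W(\ell^2)\ge|W|\ge\alpha/2$, since $\ell$ has unit gradient. So the inliers account for at most a $Cw^2/\alpha^3$ fraction of the removed weight. All Filter steps together therefore remove at most $Cw^2/\alpha^3$ inlier weight. Each one sets a weight to zero, so there are at most $n$ of them.

Each guided Cut or Delete at least halves $|W|$, so there are $O(b)$ of them. Each Trim removes more than $\alpha/4$ weight, because Step 2 did not apply. So there are at most $4/\alpha$ Trims. A guided Cut or Trim removes at most $2w^2$ inlier weight, by Markov's inequality. A guided Delete removes at most $Cw+\epsilon$, by (7.1).

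The total inlier loss is at most $Cw^2/\alpha^3+C(w+\epsilon)/\alpha\le\alpha/4$ when $c_1$ is small. This proves the claim. It also shows that the guided process ends within $2n$ iterations.

By Lemma 7.2(3) and a Chernoff bound, with probability at least $1/2$, a $\pi/2$ fraction of the probes is good in every iteration in which $\Sigma_S\not\succeq s_*I$. By Lemma 7.2(2), with probability at least $\pi/2$ this happens and the guided process also outputs a suitable $H$.

For each such trajectory, its probability under Algorithm 7.3 is at least
$$(1-\alpha)^{4/\alpha}(\alpha\pi/6)^{O(b)}=e^{-\mathrm{poly}(b)}$$
times its probability under the guided process. ∎

### 7.3 Proof of Main Theorem

*Proof of Theorem 1.2.* Take $k=\lceil e^{2b}(C_0b)^{13}\rceil=\tilde O(1/\alpha^2)$ and $n\ge(dk)^{Ck}$. Run Algorithm 7.3 independently $e^{\mathrm{poly}(b)}$ times and list the outputs. Since $\mathrm{poly}(b)=O(k)$, this takes time $n^{O(1)}$.

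By Lemma 3.3 and Theorem 7.4, with probability $0.99$ some output satisfies $D(S\|H)\le b$. Since also $D(S\|G)\le b$, Lemma 4.2 gives $\omega(G,H)\ge c\alpha/b^2$. In the additive model $S=G$, and the Bretagnolle–Huber inequality gives $\omega(G,H)\ge\frac12e^{-D(G\|H)}\ge c\alpha$. ∎

## 8 Optimal List Size

This section proves Theorem 1.3. We run local search with target $G$ itself and stop as soon as the discriminator certifies that the hypothesis accounts for enough data.

Let $T=10^4/\beta$, $L=C_0\ln T$, $k=\lceil T^2L^{13}\rceil$ and $\lambda=12\gamma/\eta$. Section 7 remains valid with this larger $k$.

A successful run of Algorithm 7.3 is a warm start for $G$. Indeed, $D(S\|G)\le\ln(2\gamma/\alpha)$ and Fact 3.1(a) give $R(G|S)\le Cb(\gamma/\alpha)^2$. Passing to the coordinates of $H$ costs a further factor $Cb$, and in these coordinates the covariance of $G$ is at least $e^{-Cb}I$. So $D(G\|H)\le B$ for some $B=\mathrm{poly}(\gamma/\alpha,L)$. We take $B\ge L$.

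> **Algorithm 8.1 (Peeling).**
>
> **Given:** $Y$, $\alpha$, $\gamma$ and $\eta$.
>
> **Operation:** Let $g_1=1$. In round $j=1,2,\dots$, put $P_j=g_jP$ and make up to $e^{\mathrm{poly}(B)}$ trials. A trial takes $H$ from a fresh run of Algorithm 7.3 and repeats the following $CB^7$ times.
> 1. Compute the discriminator $\phi$ for $(P_j,H,\lambda)$.
> 2. If $P_j(1-\phi)\ge(1-\eta)\alpha$, *accept*: set $H_j=H$, $\phi_j=\phi$ and $g_{j+1}=g_j\phi$, and begin the next round.
> 3. Otherwise update $H$ by Algorithm 6.1.
>
> **Output:** the accepted $H_1,\dots,H_m$, as soon as a round accepts nothing.

*Proof of Theorem 1.3.* Each acceptance lowers $|P_j|$ by at least $(1-\eta)\alpha$. So $m\le\frac1{(1-\eta)\alpha}\le2/\alpha$. In particular, the products used below have at most $k/3$ factors and are tests. The running time is $n^{O(1)}e^{\mathrm{poly}(B)}=n^{O(1)}2^{\mathrm{poly}(\gamma/\alpha)}$.

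**The algorithm does not halt early.** Suppose $\nu_*(g_j)\ge(1-\eta/2)\alpha$, and put $a=\alpha/\lambda\ge e^{-B}$. If $H$ is not accepted, then (5.1) gives $H(\phi)\le a$, while (G3) gives
$$\gamma G(\phi)\ge\nu_*(g_j\phi)\ge\nu_*(g_j)-P_j(1-\phi)-\epsilon\ge\eta\alpha/3.$$
So $G(\phi)\ge4a$, and Lemma 6.2 applies with target $G$ as long as $D(G\|H)\le B$. The divergence cannot become negative, so each trial accepts with probability at least $e^{-\mathrm{poly}(B)}$. With enough trials, with probability $0.999$ the algorithm halts only when $\nu_*(g_{m+1})<(1-\eta/2)\alpha$.

**Some accepted Gaussian overlaps $G$.** On this event,
$$\sum_{j\le m}\nu_*(g_j(1-\phi_j))=\alpha-\nu_*(g_{m+1})>\eta\alpha/2.$$
So for some $j$, the measure $\nu_0=g_j(1-\phi_j)\nu_*$ has mass at least $\eta\alpha^2/4$. It lives on the support of $H_j$. Lemma 4.1 gives $\nu\le\nu_0$ with $|\nu|\ge\eta\alpha^2/8$ such that $Q=\nu/|\nu|$ and $S'=\mathcal N[Q]$ satisfy
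$$D(S'\|G)\le\ln(8/\beta)\qquad\text{and}\qquad Q\le(8/\beta)^3S'.$$
For $\deg r\le k$, (G3) and (5.1) give
$$\nu\big(\min(r^2,e^k)\big)\le P_j((1-\phi_j)r^2)+e^{-k}\le(\lambda+e^{-k})H_j(r^2)+e^{-k}.$$
Since $\lambda/|\nu|\le96/\beta$, condition (5.2) holds for $H_j$ with $Q_0=Q$ and the constant function $f=97/\beta$. Theorem 5.2 yields
$$\min\big(e^{D(S'\|H_j)},T\big)\le80\cdot98/\beta<T.$$
Thus $D(S'\|H_j)\le\ln T$, and Lemma 4.2 gives $\omega(G,H_j)\ge c\beta/\log^2(1/\beta)$. ∎

## 9 Lower Bounds

This section proves Theorem 1.4. Both parts use the following reduction.

Take a finite family $(G_\theta)$ and a distribution $P_*$. In the additive model, assume $P_*\ge2\alpha G_\theta$ for all $\theta$. In the strong model, assume $\omega(P_*,G_\theta)\ge2\alpha$ for all $\theta$. The adversary can then make $Y$ an i.i.d. sample from $P_*$, except with probability $e^{-\alpha n/4}<0.01$. It uses the mixture decomposition in the first case and a maximal coupling in the second.

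Suppose that every Gaussian has overlap at least $\omega_0$ with at most a $p$ fraction of the family. Then for some $\theta$, a list of size $1/(4p)$ achieves overlap $\omega_0$ with probability less than $1/2$.

Our families consist of nondegenerate Gaussians, so degenerate hypotheses can be ignored. For $0<t<1$, let
$$h_t(x)=\tfrac12\ln(1-t+tx)-\tfrac t2\ln x.$$
This function vanishes at $1$, decreases on $(0,1]$ and increases on $[1,\infty)$.

**Lemma 9.1.** For every nondegenerate Gaussian $H$ there are $v_1,\dots,v_d>0$ such that, for all $t\in(0,1)$ and all $U=\mathrm{diag}(u_1,\dots,u_d)\succ0$,
$$\omega(\mathcal N(0,U),H)\le\exp\Big(-\sum_ih_t(u_i/v_i)\Big).$$

*Proof.* Let $V$ be the covariance of $H$. Let $v_i$ be the conditional variance of $x_i$ given $x_1,\dots,x_{i-1}$ under $H$. Whatever the mean of $H$ is,
$$\omega(\mathcal N(0,U),H)\le\int\mathcal N(0,U)^{1-t}H^t\le\frac{\det(U)^{t/2}\det(V)^{(1-t)/2}}{\det(tU+(1-t)V)^{1/2}}.$$
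A determinant is the product of the conditional variances. Each conditional variance is a minimum of linear functions of the covariance, and so is concave. Thus $\det V=\prod_iv_i$ and $\det(tU+(1-t)V)\ge\prod_i(tu_i+(1-t)v_i)$. ∎

We call $h_t(u_i/v_i)$ the *cost* of coordinate $i$.

*Proof of Theorem 1.4(1).* Let $P_*=\mathcal N(0,I)$. Obtain $G_j$ from $P_*$ by changing the variance of coordinate $j$ to $4\alpha^2$. Then $P_*\ge2\alpha G_j$.

Fix $H$ and let $t=1-1/\ln(1/\alpha)$. If $v_j\ge1/2$, then
$$\omega(G_j,H)\le(8\alpha^2)^{t/2}(1-t)^{-1/2}<C\alpha\sqrt{\ln(1/\alpha)}.$$
Each $i\ne j$ with $v_i<1/2$ costs at least $h_t(2)>0$. Put $N_0=1+\ln(1/\alpha)/h_t(2)$. If more than $N_0$ coordinates have $v_i<1/2$, then all overlaps are at most $\alpha$. So in either case $p\le N_0/d$, which tends to $0$ as $d$ grows. ∎

*Proof of Theorem 1.4(2).* The construction has two parts. The first hides slightly more information than a list of size $1/\alpha$ can encode. The second uses deletions to make the overlap at most about $\alpha$, so that mistakes on the first part push it polynomially lower.

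**The family.** Fix a large constant integer $K$, and let $L=\ln K$. For $i\le K$, obtain $E_i$ from $\mathcal N(0,I_K)$ by changing the variance of coordinate $i$ to $L^2$. Let $\bar E=\frac1K\sum_iE_i$.

The ratio $E_i/\mathcal N(0,I_K)$ lies between $1/L$ and $e^{x_i^2/2}/L$. So $E_i/\bar E\le\min(K,e^{x_i^2/2})$, and
$$D(E_i\|\bar E)\le L-\tfrac L2E_i(|x_i|\le\sqrt L)\le L-\sqrt L/4.\tag{9.1}$$

Put $\Lambda=m(L-\sqrt L/5)$, where $m$ is the largest integer with $e^{-\Lambda}\ge4\alpha$. Then $\Lambda=\ln(1/\alpha)-O(1)$. Let $J=\lceil e^{3\Lambda}\rceil$. Obtain $F_j$ from $\mathcal N(0,I_J)$ by changing the variance of coordinate $j$ to $e^{2\Lambda}$, so that $F_j\ge e^{-\Lambda}\mathcal N(0,I_J)$. For $\theta\in[K]^m$ and $j\le J$, define
$$E_\theta=\bigotimes_{l\le m}E_{\theta_l},\qquad G_{\theta,j}=E_\theta\otimes F_j,\qquad P_*=\bar E^{\otimes m}\otimes\mathcal N(0,I_J).$$

By (9.1) and the law of large numbers, the set $A=\{E_\theta\le e^\Lambda\bar E^{\otimes m}\}$ has $E_\theta(A)\ge1/2$ when $\alpha$ is small. Both $G_{\theta,j}$ and $P_*$ dominate $e^{-\Lambda}(\mathbf 1_AE_\theta)\otimes\mathcal N(0,I_J)$. Hence $\omega(P_*,G_{\theta,j})\ge2\alpha$.

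**The first $m$ blocks.** As $t\to0$, we have $h_t(x)/t\to\kappa(x)$. So we can fix a constant $t$ with $h_t(1/2)\ge t/20$ and $h_t(L^2/2)\ge tL^2/8$. Fix $H$, and call coordinate $i$ *wide* if $v_i>2$.

Suppose block $l$ has $r$ wide coordinates. Let $\mathrm{cost}(i)$ be the total cost of this block when $\theta_l=i$. It is at least $(r-1)t/20$ if $i$ is wide, and at least $tL^2/8$ otherwise. With $\xi=1/(40\sqrt L)$,
$$\sum_{i\le K}e^{-\xi\,\mathrm{cost}(i)/t}\le re^{-\xi(r-1)/20}+Ke^{-\xi L^2/8}\le C\sqrt L,$$
where $C$ does not depend on $K$. By Markov's inequality, the fraction of $\theta$ for which the $m$ blocks cost at most $2t\Lambda$ in total is at most
$$e^{2\xi\Lambda}(C\sqrt L/K)^m\le e^{-m(L-\sqrt L/10)}=e^{-(1+c_2)\Lambda},$$
for a constant $c_2\in(0,1)$.

**The last block.** If it has more than $1+40\Lambda/t$ wide coordinates, then it costs at least $2\Lambda$ for every $j$. Otherwise at most an $e^{-2\Lambda}$ fraction of the indices $j$ are wide. For all other $j$, the block costs at least $h_t(e^{2\Lambda}/2)\ge(1-t)\Lambda-O(1)$.

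So outside a $2e^{-(1+c_2)\Lambda}$ fraction of the family, the total cost is at least $(1+t)\Lambda-O(1)$. By Lemma 9.1, the overlap with $H$ is then $O(\alpha^{1+t})$. The claim follows with $c=\min(t,c_2)/2$. ∎
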